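\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathrm H}
\newcommand{\MR}{M^2(\kappa)\times\R}
\newcommand{\Q}{\mathcal Q_{\mathrm{AR}}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bs}{\mathbf s}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bc}{\mathbf c}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Embedded CMC tori and annuli in product spaces]{Embedded constant mean curvature tori and annuli in $S^2\times\R$ and $\HH^2\times\R$}
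\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the embedded tori and the properly embedded annuli of constant mean
curvature $H>0$ in $\MR$, $\kappa=\pm1$, when $4H^2+\kappa>0$. All of them belong
to an explicit two-parameter family of unduloids, whose axes may be vertical,
horizontal or tilted. No symmetry, curvature bound or asymptotic condition is
assumed. This solves the Pinkall--Sterling problem in $S^2\times\R$, and extends
the theorem of Korevaar, Kusner and Solomon on annuli to $\HH^2\times\R$ for every
$H>1/2$. The proof uses an isometric immersion of $\MR$, depending on $H$, into
the light cone of $\R^{4,2}$. Its hyperplane sections provide a family of balls,
and we show that the curvature of the largest inscribed ball is a subsolution of
the equation satisfied by the norm of the Abresch--Rosenberg differential.
\end{abstract}

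\maketitle

\section{Introduction and main results}

A constant mean curvature (CMC) surface in $\MR$ carries a holomorphic quadratic
differential $\Q$, discovered by Abresch and Rosenberg \cite{AR}. Alencar and
Rosenberg \cite{AlR} have recently shown that holomorphy of $\Q$ characterizes
CMC surfaces in the spaces $E(\kappa,\tau)$ with $\tau\ne0$, and that in the
products the exceptions form an explicit noncompact family. In genus zero $\Q$
vanishes, and this classifies the CMC spheres. On a CMC torus $\Q$ has no zeros.
We use this fact to classify the embedded tori, and then the embedded annuli.

In $\R^3$, the properly embedded annuli with constant $H>0$ are Delaunay's
unduloids, by Korevaar, Kusner and Solomon \cite{KKS}. In $S^3$, the embedded CMC
tori are rotational, by Brendle's solution of the Lawson conjecture \cite{Br} and
the solution of the Pinkall--Sterling conjecture by Andrews and Li \cite{AL}. In
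the product spaces neither statement survives in this form: Manzano and Torralbo
\cite{MT14,MT22} found embedded annuli and tori with no continuous symmetry. We
show that what survives is the description of an unduloid as an envelope of
spheres.

Throughout, surfaces are smooth and connected, $\kappa=\pm1$, and
\[
 H>0,\qquad \chi:=1+\frac{\kappa}{4H^2}>0 .
\]
An \emph{$H$-surface} is a surface of constant mean curvature $H$. Put
$\cs d=\cos d$ and $\ch z=\cosh(\sqrt\chi\,z)$ if $\kappa=1$; put $\cs d=\cosh d$
and $\ch z=\cos(\sqrt\chi\,z)$ if $\kappa=-1$. For $(p_0,z_0)\in\MR$ and
$\gamma\in\R$, let $\cK(p_0,z_0,\gamma)$ be the component containing $(p_0,z_0)$
of the set of points $(p,z)$ such that
\begin{equation}\label{eq:ball}
 \kappa\Bigl[\chi\sqrt{\gamma^2+1}\,\cs d(p,p_0)-\sqrt{\gamma^2+\chi}\,\ch(z-z_0)-(\chi-1)\gamma\Bigr]\ge0 .
\end{equation}
This is a rotationally invariant closed ball. Fix a geodesic $p_0(\sigma)$ of
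$M^2(\kappa)$, parametrized by arclength. For $a\ge0$ and $\alpha\in[0,\pi/2]$
consider the system
\begin{equation}\label{eq:ode}
\begin{gathered}
 \dot\gamma^2=(a^2-\gamma^2)(\gamma^2+\chi\cos^2\alpha+\sin^2\alpha),\\
 \dot\sigma=\frac{\sqrt{a^2+1}\,\cos\alpha}{2H(\gamma^2+1)},\qquad
 \dot z_0=\frac{\sqrt{a^2+\chi}\,\sin\alpha}{2H(\gamma^2+\chi)},
\end{gathered}
\end{equation}
where $\gamma$ is the Jacobi elliptic function oscillating between $-a$ and $a$.
The \emph{unduloid} $U(a,\alpha)$ is the envelope of the balls
$\cK(p_0(\sigma),z_0,\gamma)$ along this curve. We prove in
Section~\ref{sec:unduloids} that it is a complete, periodic, immersed $H$-annulus.
It is rotational if $\alpha=\pi/2$, and we call it \emph{horizontal} if
$\alpha=0$. For $a=0$ it is a tube, invariant under a one-parameter group.

\begin{theorem}\label{thm:tori}
Up to congruence, the embedded $H$-tori in $S^2\times\R$ are exactly the following:
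\begin{enumerate}
\item[(a)] the rotational torus covered by $U(0,0)$;
\item[(b)] for each integer $m\ge2$ with
$\cot\frac{\pi}{2m}<2H<\sqrt{m^2-1}$, the torus covered by the unique horizontal
unduloid $U(a,0)$, $a>0$, of period $2\pi/m$.
\end{enumerate}
In particular, for $H\le1/2$ the rotational torus is the only one.
\end{theorem}

\begin{theorem}\label{thm:annuli}
Every properly embedded $H$-annulus in $\MR$ is congruent to an unduloid. In
$\HH^2\times\R$ the unduloids $U(a,\alpha)$, $a\ge0$, $0\le\alpha\le\pi/2$, are
all properly embedded and pairwise noncongruent.
\end{theorem}

For other finite topological types we obtain the following description.

\begin{theorem}\label{thm:finite}
Let $\Sigma$ be a noncompact, properly embedded $H$-surface of finite topology in
$\MR$. Then:
\begin{enumerate}
\item[(a)] $\Sigma$ has bounded second fundamental form;
\item[(b)] $\Sigma$ is conformally a finitely punctured closed surface, and $\Q$
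has a pole of order exactly two at each puncture;
\item[(c)] if $x_j$ diverges in $\Sigma$ and is moved to a fixed point by
isometries, a subsequence of the pointed immersions $(\Sigma,x_j)$ converges
smoothly to a covering of an unduloid.
\end{enumerate}
\end{theorem}

We do not prove uniqueness of the limit in (c), nor a rate of convergence. The
method uses the product structure, and we make no claim for $\tau\ne0$.

\subsection{Strategy and organization.}
Section~\ref{sec:context} reviews the known examples and the origin of the
methods. In Section~\ref{sec:formalism} we realize the balls \eqref{eq:ball} as
hyperplane sections of an immersion of $\MR$ into a light cone. Let $b$ be the
suitably normalized norm of $\Q$; away from its zeros, $\Delta\log b=2K$. The
largest ball inscribed at a point of an embedded surface defines a function
$\bar\mu\ge b$, and Section~\ref{sec:inscribed} proves the main inequality
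\begin{equation}\label{eq:main}
 \Delta\log\bar\mu\ \ge\ 2K+2H\Bigl(\bar\mu-\frac{b^2}{\bar\mu}\Bigr).
\end{equation}
If the flat metric $|\Q|$ is complete and has no singularities, this forces
$\bar\mu=b$. Section~\ref{sec:unduloids} shows that the inscribed balls then move
along a spacelike geodesic in the Lorentzian manifold of all balls, which gives
\eqref{eq:ode}. Section~\ref{sec:tori} proves Theorem~\ref{thm:tori}. In
Section~\ref{sec:annuli} a second use of \eqref{eq:main} yields local area bounds,
from which we derive Theorems~\ref{thm:annuli} and~\ref{thm:finite}. The Appendix
contains the two computations behind \eqref{eq:main}.

\section{Examples and related results}\label{sec:context}

The rotational $H$-surfaces were found by Hsiang and Hsiang \cite{HsHs} and by
Pedrosa and Ritor\'e \cite{PR}; the torus in Theorem~\ref{thm:tori}(a) is one of
them. For invariant tubes in $\HH^2\times\R$, including tilted ones, see
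\cite{On,Vr}. Manzano and Torralbo constructed horizontal unduloids by a conjugate
Plateau method \cite{MT14}, and proved that they are embedded in $\HH^2\times\R$
and give embedded tori in $S^2\times\R$ \cite{MT22}. So the existence part of
Theorem~\ref{thm:tori} is known, and the new content is that the list is complete.
The formulas \eqref{eq:ball}--\eqref{eq:ode}, and the family of tilted unduloids
with $a>0$, appear to be new. Table~\ref{tab} lists the closest uniqueness
theorems. We also recall that closed embedded $H$-surfaces in $\HH^2\times\R$ are
spheres \cite{HsHs}, and that for $H>1/2$ a properly embedded one of finite
topology cannot have exactly one end \cite{EGR}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|>{\raggedright\arraybackslash}p{2.1cm}|>{\raggedright\arraybackslash}p{1.9cm}|>{\raggedright\arraybackslash}p{4.5cm}|>{\raggedright\arraybackslash}p{2.4cm}|}
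\hline
Result & Space & Surface & Conclusion\\ \hline
\cite{KKS} & $\R^3$ & properly embedded annulus, $H>0$ & rotational\\ \hline
\cite{Br}, \cite{AL} & $S^3$ & embedded CMC torus & rotational\\ \hline
\cite{AR} & $\MR$ & immersed CMC sphere & rotational\\ \hline
\cite{HKS} & $S^2\times\R$ & properly embedded minimal annulus & foliated by circles\\ \hline
\cite{Ma} & $\HH^2\times\R$ & properly embedded CMC, finite topology, inside a vertical cylinder & rotational\\ \hline
Theorems \ref{thm:tori}, \ref{thm:annuli} & $\MR$ & properly embedded torus or annulus, $H>0$, $4H^2+\kappa>0$ & unduloid\\ \hline
\end{tabular}
\caption{Uniqueness theorems for spheres, tori and annuli.}\label{tab}
\end{table}

The use of inscribed balls in a two-point maximum principle is due to Andrews
\cite{An}, and its viscosity form to Andrews, Langford and McCoy \cite{ALM}. The
comparison with the norm of the Hopf differential is the idea of \cite{Br,AL}.
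Those arguments need umbilical spheres in a space form. Our contribution is a
family of balls that plays the same role for $\Q$; the linear algebra is that of
Lie sphere geometry \cite{Ce}. In Section~\ref{sec:annuli} we use Ilmanen's local
Gauss--Bonnet argument \cite{Il}, the flux of \cite{KKS}, and a second variation
argument of Frankel type \cite{Fr}. For curvature estimates in $\R^3$ see Meeks
and Tinaglia \cite{MeT}, and for a chord-arc bound in $S^3$ see \cite{HKS15}.

\section{Geometric formalism and the family of balls}\label{sec:formalism}

\emph{Conventions.} We identify vectors with $1$-forms, and symmetric
endomorphisms with bilinear forms. Put $k=\kappa/(2H)$, so that $2H\chi=2H+k$, and
let $\xi=\partial_z$. For a unit vector $N$ write
\[
 u=\ip N\xi,\qquad T=\xi-uN,\qquad R=|T|,\qquad \beta=kuT,\qquad E=H+\tfrac12kR^2 .
\]
Then $u^2+R^2=1$ and $E\ge\min\{H,H\chi\}>0$. On a surface with unit normal $N$,
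shape operator $S=-\overline\nabla N$ and Gauss curvature $K$, define
\[
 B=S-\bigl(H-\tfrac12kR^2\bigr)I-k\,T\otimes T .
\]
Since $\xi$ is parallel,
\begin{equation}\label{eq:structure}
 \nabla T=uS,\qquad \nabla u=-ST=-(B+E)T,\qquad K=\det S+\kappa u^2 .
\end{equation}
On an $H$-surface, oriented by its mean curvature vector, $B$ is trace free; we
denote its eigenvalues by $\pm b$, with $b\ge0$. The $(2,0)$-part of $2HB$ is
$\Q$, and its holomorphy \cite{AR} gives
\begin{equation}\label{eq:codazzi}
 \dv B=0,\qquad \Delta\log b=2K\quad\text{where }b>0 .
\end{equation}
We also use the following part of the classification in \cite{AR}: when
$4H^2+\kappa>0$, a complete $H$-surface with $\Q\equiv0$ is a sphere.

\subsection{An immersion into the light cone}
View $M^2(\kappa)$ as the quadric $\ip pp=1/\kappa$ in $V_1=\R^3$, or as its upper
sheet in $V_1=\R^{2,1}$. Let $V_2$ be a Lorentzian plane if $\kappa=1$, and a
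Euclidean plane if $\kappa=-1$. Let $\be(z)$ be a curve in $V_2$ with
\[
 \ip{\be'}{\be'}=1,\qquad \be''=\kappa\chi\,\be,\qquad \ip\be\be=-\frac1{\kappa\chi}.
\]
The orthogonal sum $V=V_1\oplus V_2\oplus\R\bc$, where
$\ip\bc\bc=-1/(4H^2\chi)$, has signature $(4,2)$. The map
\[
 f(p,z)=p+\be(z)+\bc
\]
is an isometric immersion of $\MR$ with $\ip ff=0$. For points $q=(p,z)$ and
$q'=(p',z')$ put $\delta=-\ip{f(q)}{f(q')}$. Then $\delta=\delta_h+\delta_v$, where
\[
 \delta_h=\frac{1-\cs d(p,p')}\kappa\ge0,\qquad \delta_v=\frac{\ch(z-z')-1}{\kappa\chi}\ge0 .
\]
As functions of $q$ these satisfy
\begin{equation}\label{eq:eikonal}
 |\overline\nabla\delta_h|^2=2\delta_h-\kappa\delta_h^2,\qquad
 |\overline\nabla\delta_v|^2=2\delta_v+\kappa\chi\delta_v^2 .
\end{equation}
Let $P$ be the symmetric operator on $V$ equal to $2H$ on $V_1$, to $2H\chi$ on
$V_2$, and to $0$ on $\bc$. The vector $Pf$ is orthogonal to $f$ and to the image
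of $df$, and
\begin{equation}\label{eq:Pf}
 \ip{Pf}{Pf}=-1,\qquad \ip{Pf(q)}{f(q')}=-2H\delta-k\delta_v .
\end{equation}

Given a point $q$, a unit vector $N$ at $q$ and a number $\mu$, put $\bn=df(N)$ and
\begin{equation}\label{eq:s}
 s=\bn+Pf+\lambda f,\qquad \lambda=\mu-E .
\end{equation}
This vector is null, and it is orthogonal to $f$ and to $df(N^\perp)$. From
$P\bn=2H\bn+ku\,df(\xi)$ and $P^2f=(2H+k)Pf-\kappa p$ we get
\begin{equation}\label{eq:Ps}
 Ps=(2H+ku^2)\bn+df(\beta)+(2H+k+\lambda)Pf-\kappa p .
\end{equation}
Since $\kappa\ip ps=2H+\lambda$, it follows that
\begin{equation}\label{eq:Pss}
 \ip{Ps}f=-1,\qquad \ip{Ps}s=-2\mu .
\end{equation}

Now let $N$ be the normal of a surface and let $\mu$ be a smooth function on it.
Put $A=\mu I-B$. The ambient Hessian of $f$ is
$k\,dz^2\,Pf-\kappa\ip\cdot\cdot\,p$. Hence, on the surface,
\begin{equation}\label{eq:hess}
 \nabla^2f=S\,\bn+k\,T\otimes T\,Pf-\kappa I\,p,\qquad \ip s{\nabla^2f}=-A .
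\end{equation}
In the same way $d\bn=-df\circ S+\beta\,Pf$ and $d(Pf)=2H\,df+k\,dz\,df(\xi)$.
By \eqref{eq:structure}, $\nabla E=(B+E)\beta$, and therefore
\begin{equation}\label{eq:ds}
 ds=\beta\,s+df\circ A+\iota\,f,\qquad \iota:=\nabla\mu-(\mu+B)\beta .
\end{equation}

\subsection{The balls}
Let $\cL$ be the $4$-manifold of triples $(p_0,z_0,\gamma)$, and define
$\bs:\cL\to V$ by
\[
 \bs=2\sqrt H\,\Bigl(\sqrt{\gamma^2+1}\;p_0+\sqrt{\gamma^2+\chi}\;\be(z_0)+\gamma\,\bc\Bigr).
\]
Then $\ip\bs\bs=0$ and $\ip{P\bs}\bs=-2$. The function $\Phi=\ip\bs f$ is
$2\sqrt H/\chi$ times the left side of \eqref{eq:ball}. The map $\bs$ is an
immersion, with normal space spanned by $\bs$ and $P\bs$, and it induces on $\cL$
the Lorentzian metric
\begin{equation}\label{eq:metric}
 4H\bigl[(\gamma^2+1)\,|dp_0|^2+(\gamma^2+\chi)\,dz_0^2\bigr]-\frac{d\gamma^2}{H(\gamma^2+1)(\gamma^2+\chi)} .
\end{equation}

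\begin{lemma}[The balls]\label{lem:balls}
Each $\cK=\cK(p_0,z_0,\gamma)$ is a smooth closed ball. Moreover:
\begin{enumerate}
\item[(i)] For every $q$, $N$ and $\mu>0$, the vector $s/\sqrt\mu$ is the vector
$\bs$ of a ball with inner normal $N$ at $q\in\partial\cK$. If $\mu$ increases,
the new ball lies in the interior of the old one, except for $q$.
\item[(ii)] Conversely, if $q\in\partial\cK$ has inner normal $N$, then
$\bs=s/\sqrt\mu$ with $\mu=|\overline\nabla\Phi(q)|^{-2}$. At this point
$\partial\cK$ has $B=\mu I$. In particular its mean curvature is $H+\mu$, and its
meridians have curvature $E+\mu>0$.
\item[(iii)] For $q\in\partial\cK$, the differential of $\ip\bs{f(q)}$ on $\cL$ is
a nonzero null covector. Concentric balls are strictly nested.
\end{enumerate}
\end{lemma}

\begin{proof}
At the center, the bracket in \eqref{eq:ball} is a strictly convex function of
$\chi$ that vanishes at $\chi=1$ and is nonpositive at $\chi=0$. So it has the sign
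of $\kappa$, and $\Phi>0$ there. If $\kappa=1$, then $\Phi<0$ where
$d(p,p_0)=\pi$. If $\kappa=-1$, then $\Phi<0$ where $|z-z_0|=\pi/\sqrt\chi$. Within
these limits $\Phi$ has negative derivative in $d(p,p_0)>0$ and in $|z-z_0|>0$, and
it is negative outside a compact set. Thus $\cK$ is a smooth ball. For $\kappa=-1$
the other components of $\{\Phi\ge0\}$ are its vertical translates by multiples of
$2\pi/\sqrt\chi$. In both cases $\delta>0$ on pairs of distinct points of $\cK$.

(i) The equations $\ip\bs\bs=0$ and $\ip{P\bs}\bs=-2$ determine the norms of the
$V_1$- and $V_2$-components in terms of the coefficient of $\bc$. By
\eqref{eq:Pss}, it remains to see that the timelike one of these components lies
in the correct half-cone. This follows from $2H+\lambda>0$ if $\kappa=-1$, and from
$2H+k+\lambda>0$ if $\kappa=1$. For $\kappa=-1$ we choose $z_0$ within
$\pi/\sqrt\chi$ of the height of $q$. The nesting follows from
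$\partial_\mu\ip s{f(q')}=-\delta(q,q')$.

(ii) The null vector $\bs$ is orthogonal to $f$ and $df(N^\perp)$. So it equals
$|\overline\nabla\Phi|(\bn\pm Pf)$ modulo $f$. The sign is constant on the
connected set of pairs $(\cK,q)$, and it is $+$ by (i). Now use \eqref{eq:Pss}, and
apply \eqref{eq:hess} to the surface $\partial\cK$, on which $\Phi\equiv0$.

(iii) The tangent space of $\cL$ projects isometrically onto the Lorentzian space
$\bs^\perp/\R\bs$. There $f(q)$ defines a null vector, which is nonzero since
$\ip{Pf}f=0\ne\ip{P\bs}\bs$. In particular $\partial_\gamma\Phi\ne0$ on
$\partial\cK$.
\end{proof}

\section{The inscribed curvature}\label{sec:inscribed}

Let $\Sigma$ be a properly embedded $H$-surface. It separates the simply connected
space $\MR$; let $\Omega$ be the side into which $N$ points. For $x\in\Sigma$ and
$\mu>0$, let $\cK(x,\mu)$ be the ball of Lemma~\ref{lem:balls}(i). Define
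\[
 \bar\mu(x)=\inf\{\mu>0:\ \cK(x,\mu)\subset\overline\Omega\}.
\]

\begin{lemma}\label{lem:cont}
The function $\bar\mu$ is finite and continuous, and $\bar\mu\ge b$. If
$\bar\mu(x)>b(x)$, then $\cK(x,\bar\mu(x))$ touches $\Sigma$ at a point $y\ne x$.
\end{lemma}

\begin{proof}
By \eqref{eq:hess}, the function $y\mapsto\ip{s(x)}{f(y)}$ on $\Sigma$ has a
critical point at $x$, with Hessian $B-\mu I$. Hence $\bar\mu\ge b$. Call $(x,\mu)$
\emph{strict} if $\mu>b(x)$ and $\cK(x,\mu)\cap\Sigma=\{x\}$. This implies
$\cK(x,\mu)\subset\overline\Omega$. It is an open condition, because the critical
point is then a nondegenerate maximum. It holds for large $\mu$, since the balls
shrink to $x$, and by nesting it holds whenever $\mu>\bar\mu(x)$. This gives
finiteness, upper semicontinuity and the last assertion. Lower semicontinuity
holds because inclusion in $\overline\Omega$ is a closed condition.
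\end{proof}

\begin{proposition}[Main inequality]\label{prop:main}
On $\{\bar\mu>0\}$, inequality \eqref{eq:main} holds in the viscosity sense.
\end{proposition}

\begin{proof}
Let $\mu\ge\bar\mu$ be smooth near $x_0$, with $\mu(x_0)=\bar\mu(x_0)>0$. We must
show that $\Delta\log\mu\ge2K+2H(\mu-b^2/\mu)$ at $x_0$. If $\mu(x_0)=b(x_0)$, then
$\log\mu$ touches $\log b$ from above, and \eqref{eq:codazzi} suffices. Otherwise
let $y_0\ne x_0$ be a second point of contact. Since
$\cK(x,\mu(x))\subset\overline\Omega$, the function
\[
 Z(x,y)=\ip{s(x)}{f(y)}
\]
has a local maximum, equal to $0$, at $(x_0,y_0)$. We write $F$ and $dF$ for the
values of $f$ and $df$ at $y_0$. All other quantities are taken at $x_0$. Note that
$\delta=-\ip fF>0$.

\emph{Step 1: derivatives in $y$.} The ball $\cK(x_0,\mu)$ has inner normal
$N(y_0)$ at $y_0$. By Lemma~\ref{lem:balls}(ii), $s=\vartheta s_1$, where
$\vartheta>0$ and $s_1$ is the vector \eqref{eq:s} at $y_0$ with parameter
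$\mu/\vartheta^2$. Then \eqref{eq:Pss} and \eqref{eq:hess} give
\[
 \vartheta=-\ip{Ps}F,\qquad \Delta_yZ=-2\mu/\vartheta .
\]

\emph{Step 2: mixed derivatives.} Let $v=\nabla\log\delta$ be the gradient in $x$.
By \eqref{eq:ds}, the condition $\ip{ds}F=0$ reads
\begin{equation}\label{eq:first}
 \iota=-Av .
\end{equation}
Thus $ds(X)=\beta(X)s+J(AX)$, where $JX=df(X)-\ip vXf$. The vectors $s$ and $F$ are
null, orthogonal and independent, so
$\{s,F\}^\perp/\operatorname{span}(s,F)$ is a Euclidean plane. Both $J$ and $dF$
map isometrically onto it. This defines an isometry
$O:T_{x_0}\Sigma\to T_{y_0}\Sigma$, and the mixed Hessian of $Z$ is
\[
 \ip{ds(X)}{dF(Y)}=\ip{OAX}Y .
\]

\emph{Step 3: the maximum principle.} Let $X_1,X_2$ be orthonormal at $x_0$.
Summing the Hessian of $Z$ over the vectors $(X_i,\vartheta OX_i)$ gives
\[
 0\ge\ip{\Delta s}F+2\vartheta\tr A-2\mu\vartheta=\ip{\Delta s-2\mu Ps}F .
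\]
Put $\theta=\delta_v/\delta\in[0,1]$, $w=v+\beta$ and
\begin{equation}\label{eq:Ups}
 \Upsilon=|w|^2+2k\mu(\theta-u^2).
\end{equation}
Fact~\ref{fact:identity} shows that \eqref{eq:first} implies
\begin{equation}\label{eq:identity}
 \frac{\ip{\Delta s-2\mu Ps}F}\delta
 =-\mu(\Delta\log\mu-2K)+(\mu^2-b^2)\Bigl(2H+\frac\Upsilon\mu\Bigr),
\end{equation}
and Fact~\ref{fact:sign} shows that $\Upsilon\ge0$. The proposition follows.
\end{proof}

We write $g_0$ for the induced metric multiplied by $b$. It is a constant multiple
of $|\Q|$, and it is flat on $\{b>0\}$.

\begin{lemma}\label{lem:KO}
Suppose that a Euclidean disc of radius $r$ is isometrically immersed in
$(\{b>0\},g_0)$ with center $x$. Then
$0\le\log(\bar\mu/b)(x)\le\sqrt{12/H}\;r^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:main} and \eqref{eq:codazzi}, $h=\log(\bar\mu/b)\ge0$ is a viscosity
solution of
\[
 \Delta_{g_0}h\ge4H\sinh h\ge\tfrac{2}{3}Hh^3 .
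\]
Let $\rho$ be the distance to the center. The Keller--Osserman barrier
$h_1=\sqrt{12/H}\;r/(r^2-\rho^2)$ satisfies $\Delta_{g_0}h_1\le\frac23Hh_1^3$ and
blows up at the boundary. So $h-h_1$ has no positive maximum, and $h\le h_1$.
\end{proof}

\section{The unduloids}\label{sec:unduloids}

\subsection{Geodesics of $\cL$}
Consider a spacelike geodesic of the warped metric \eqref{eq:metric}, parametrized
with squared speed $1/H$. The point $p_0$ moves on a geodesic of $M^2(\kappa)$, with
arclength $\sigma$, and
\begin{equation}\label{eq:momenta}
 j_1=2H(\gamma^2+1)\dot\sigma,\qquad j_2=2H(\gamma^2+\chi)\dot z_0
\end{equation}
are constant. After reflections we may assume $j_1,j_2\ge0$. The function $\gamma$
solves a conservative system with one degree of freedom and energy equation
\[
 \frac{\dot\gamma^2}{(\gamma^2+1)(\gamma^2+\chi)}-\frac{j_1^2}{\gamma^2+1}-\frac{j_2^2}{\gamma^2+\chi}=-1 .
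\]
The potential is even, tends to $0$ at infinity, and has no critical point other
than its minimum $\gamma=0$. So either $\gamma\equiv0$, or $\gamma$ oscillates
between two values $\pm a$. We can therefore write $j_1=\sqrt{a^2+1}\cos\alpha$ and
$j_2=\sqrt{a^2+\chi}\sin\alpha$, and the equations become \eqref{eq:ode}.

From now on we parametrize these geodesics by a variable $t$ with
$\ip{\bs'}{\bs'}=4$. The normal space of $\cL$ is spanned by $\bs$ and $P\bs$, and
$\ip{\bs''}\bs=-4$. So the geodesic equation is
\begin{equation}\label{eq:geodesic}
 \bs''-2P\bs\in\R\,\bs .
\end{equation}
Let $\cK(t)$ be the corresponding balls, and put $\Phi(t,q)=\ip{\bs(t)}{f(q)}$. The
envelope is the set
\[
 U=\{(t,q):\ q\in\partial\cK(t),\ \Phi_t(t,q)=0\},
\]
mapped to $\MR$ by $(t,q)\mapsto q$.

\begin{proposition}[Existence]\label{prop:exist}
The envelope $U$ is a complete, periodic, immersed $H$-annulus.
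\end{proposition}

\begin{proof}
At a point of $U$ let $\mu=|\overline\nabla\Phi|^{-2}$. By \eqref{eq:geodesic} and
\eqref{eq:Pss},
\begin{equation}\label{eq:Phitt}
 \Phi_{tt}=2\ip{P\bs}f=-2/\sqrt\mu<0 .
\end{equation}
So $\Phi_t=0$ can be solved locally for $t=t(q)$, and $U$ is immersed as the zero
set of $\Psi(q)=\Phi(t(q),q)$. We have $\overline\nabla\Psi=\overline\nabla\Phi$ and
$\overline\nabla{}^2\Psi=\overline\nabla{}^2\Phi-(d\Phi_t)^2/\Phi_{tt}$. The
tangent plane is mapped by $df$ isometrically onto
$\{\bs,f\}^\perp/\operatorname{span}(\bs,f)$, and $\bs'\in\{\bs,f\}^\perp$. Hence
the tangential gradient of $\Phi_t$ has squared length $4$. By
Lemma~\ref{lem:balls}(ii), the shape operator of $U$ has trace
\[
 2(H+\mu)+\frac{4\sqrt\mu}{\Phi_{tt}}=2H .
\]
The map $q\mapsto\R f(q)$ from $\partial\cK(t)$ to the $2$-sphere of null lines in
$\bs^\perp/\R\bs$ is a conformal local diffeomorphism, hence a diffeomorphism. As
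$\bs'$ is spacelike, the equation $\Phi_t=0$ cuts out a circle. Thus $U$ is an
annulus. By \eqref{eq:ode}, it is invariant with compact quotient under a
translation in $(\sigma,z)$, and so it is complete.
\end{proof}

\subsection{The case of equality}

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $\Sigma$ be a complete immersed $H$-surface with $b>0$, and define $s$ by
\eqref{eq:s} with $\mu=b$. Suppose that, for every $x$, the function
$y\mapsto\ip{s(x)}{f(y)}$ has a local maximum at $x$. Then the universal cover of
$\Sigma$ covers an unduloid, whose balls are the balls $\cK(x,b(x))$.
\end{proposition}

\begin{proof}
On the universal cover choose an orthonormal frame with $BX_1=bX_1$ and
$BX_2=-bX_2$. Then $AX_1=0$ and $AX_2=2bX_2$. Denote derivatives along an integral
curve of $X_1$ by dots. By \eqref{eq:hess} and \eqref{eq:ds},
\[
 \ip s{\dot f}=\ip s{\ddot f}=0,\qquad \dot s=\beta(X_1)s+\iota(X_1)f .
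\]
Hence $\ip s{\dddot f}=-\ip{\dot s}{\ddot f}=\iota(X_1)$, and this must vanish at a
local maximum. So $\dot s\in\R s$, and the normalized vector $\bs=s/\sqrt b$ is
constant along the curve.

The form $\sqrt b\,X_2$ is closed, being a constant multiple of the imaginary part
of $\sqrt{\Q}$. Write it as $dt$. Locally $\bs=\bs(t)$, and \eqref{eq:ds} gives
$\bs'\equiv2\,df(X_2)$ modulo $\bs$ and $f$. Therefore
\[
 \ip{\bs'}{\bs'}=4,\qquad \ip{\bs'}f=0,\qquad \ip{\bs''}f=-2/\sqrt b=2\ip{P\bs}f .
\]
So $\bs''-2P\bs$ is orthogonal to $f$, and also to $\bs$ and $\bs'$. It is constant
along the integral curves of $X_1$, hence orthogonal to $\dot f$ and $\ddot f$ as
well. The vectors $\bs',f,\dot f,\ddot f$ lie in $\bs^\perp$ and have a nonsingular
Gram matrix. Together with $\bs$ they therefore span $\bs^\perp$, and
\eqref{eq:geodesic} follows.

By continuation along paths, all the balls $\cK(x,b(x))$ lie on a single geodesic,
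at the parameters $t(x)$. The map $x\mapsto(t(x),x)$ is a local isometry from a
complete surface to the envelope of this geodesic, hence a covering.
\end{proof}

\subsection{Embeddedness}
Let $(\sigma,y)$ be Fermi coordinates about the geodesic $p_0(\sigma)$. For
$\kappa=-1$ they are global. For $\kappa=1$ they are global on the universal cover
of $S^2$ minus two poles, and balls of horizontal radius less than $\pi/2$ lift to
the product of this cover with $\R$.

\begin{proposition}\label{prop:embedded}
Suppose that $\kappa=-1$, or that $\kappa=1$ and all the balls $\cK(t)$ have
horizontal radius less than $\pi/2$. Then $U$ is properly embedded in the space
with coordinates $(\sigma,y,z)$, and it meets the interior of no $\cK(t)$.
\end{proposition}

\begin{proof}
We show that $I(q)=\{t:q\in\cK(t)\}$ is connected for every $q$. This suffices. If
$(t,q)\in U$, then $t$ is isolated in $I(q)$ by \eqref{eq:Phitt}, so $I(q)=\{t\}$.
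Properness is clear, since the centers diverge.

\emph{Step 1: a criterion.} Let $\Gamma$ be a coordinate line, or a straight line in
the plane $y=0$. Suppose that it meets $\cK(t)$ exactly for $t\in[t_1,t_2]$, in an
interval $[r_-(t),r_+(t)]$, and that it is transverse to $\partial\cK(t)$ for
$t_1<t<t_2$. By \eqref{eq:Phitt}, all critical points of $r_+$ and of $-r_-$ in
$(t_1,t_2)$ are strict local maxima. So these functions have connected superlevel
sets, and $I(q)$ is connected for every $q\in\Gamma$.

\emph{Step 2: the plane $y=0$.} The sections $D(t)$ of the balls by this plane are
strictly convex, by Lemma~\ref{lem:balls}(ii). Put $\ell=j_1\sigma+j_2z$, and let
$q$ maximize $\ell$ on $D(t)$. The differential of $\ip\bs{f(q)}$ on $\cL$ is null,
and its part in the variables $(p_0,z_0)$ is a positive multiple of
$j_1\,d\sigma+j_2\,dz_0$. By \eqref{eq:metric} and \eqref{eq:momenta}, this part is
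dual to a positive multiple of the velocity of the center. Since $\bs'$ is
spacelike, it follows that $\Phi_t(t,q)>0$. In the same way $\Phi_t<0$ at the
minimum point. Thus $\max_{D(t)}\ell$ and $\min_{D(t)}\ell$ are strictly increasing,
and Step~1 applies to the lines $\ell=\text{const}$.

\emph{Step 3: the remaining points.} Since $\cs d=\cs y\,\cs(\sigma-\sigma(t))$, the
function $\Phi$ has negative derivative in $|y|>0$. So the $y$-line through a point
$q_0$ of the plane meets $\cK(t)$ exactly for $t\in I(q_0)$. If $t$ is interior to
$I(q_0)$, then $\Phi(t,q_0)>0$, because a zero would be a local minimum in $t$,
contrary to \eqref{eq:Phitt}. Hence Step~1 applies to this line.
\end{proof}

\section{Proof of Theorem~\ref{thm:tori}}\label{sec:tori}

Let $\kappa=1$. We first compute the increase $L(a)$ of $\sigma$ over one period of
$\gamma$, for $\alpha=0$ and $a>0$. Put $c=a/\sqrt{1+a^2}$ and substitute
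$\gamma/\sqrt{1+\gamma^2}=c\sin\psi$ in \eqref{eq:ode}. This gives
\[
 L(a)=\frac2H\int_0^{\pi/2}\Bigl(\chi+\frac{c^2\sin^2\psi}{1-c^2\sin^2\psi}\Bigr)^{-1/2}d\psi .
\]
So $L$ decreases strictly, from $2\pi/\sqrt{4H^2+1}$ as $a\to0$ to
$4\arctan\frac1{2H}$ as $a\to\infty$. For a positive integer $m$, the equation
$L(a)=2\pi/m$ thus has a solution exactly when
$\cot\frac\pi{2m}<2H<\sqrt{m^2-1}$, and the solution is unique. These inequalities
force $m\ge2$ and $H>1/2$.

Let $\Sigma$ be an embedded $H$-torus. As it is not a sphere, $\Q\not\equiv0$, and
so $\Q$ has no zeros. Lemma~\ref{lem:KO} applies with arbitrarily large $r$ and
gives $\bar\mu=b$. By Proposition~\ref{prop:rigid}, $\Sigma$ is the image of an
unduloid $U(a,\alpha)$ whose balls all lie in $\overline\Omega$ and touch $\Sigma$.
Compactness forces $\alpha=0$. If two values of $\sigma$ differ by $2\pi$, the
corresponding balls are concentric. Neither can lie in the interior of the other, so
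they coincide, by Lemma~\ref{lem:balls}(iii). Hence $\gamma$ is a $2\pi$-periodic
function of $\sigma$. If $a>0$, its least period is $L(a)$, and so $L(a)=2\pi/m$.

Conversely, in cases (a) and (b) we have $\gamma\equiv0$ or $\chi<2$. Then
\eqref{eq:ball} fails where $d(p,p_0)=\pi/2$, and Proposition~\ref{prop:embedded}
applies. The lifted unduloid is embedded and invariant under
$\sigma\mapsto\sigma+2\pi$. It therefore covers an embedded torus. \qed

\section{Proof of Theorems~\ref{thm:annuli} and~\ref{thm:finite}}\label{sec:annuli}

In this section $\Sigma$ is a noncompact, properly embedded $H$-surface of finite
topology. The letters $c$ and $C$ denote positive constants, which may depend on
$\Sigma$ but not on points of it.

\subsection{Area and curvature bounds}

\begin{lemma}\label{lem:area}
The area of $\Sigma$ and the integral of $|S|^2$ are uniformly bounded in geodesic
balls of $\MR$ of any fixed radius.
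\end{lemma}

\begin{proof}
Fix a center, let $\Sigma_r$ be the part of $\Sigma$ in the geodesic ball of radius
$r$, and put $\mathcal A(r)=1+\operatorname{Area}(\Sigma_r)$. For
$\frac12\le r<r+\varepsilon\le1$ let $\psi$ be a standard ambient cutoff function,
equal to $1$ up to radius $r$ and to $0$ beyond radius $r+\varepsilon$.

\emph{Step 1: local Gauss--Bonnet} (compare \cite{Il}). Put $\varphi=\psi^2$. If a
regular level set of $\varphi|_\Sigma$ has $n$ components, the Euler characteristic
of the superlevel set is at least $-n-2\operatorname{genus}(\Sigma)$. By Fenchel's
theorem in normal coordinates, $n\le C\int(1+|\vec k|)$, where $\vec k$ is the
ambient curvature vector of the level set. Moreover
\[
 |\vec k|\,|\nabla\varphi|\le C\bigl(|\overline\nabla{}^2\varphi|+|S|\,|\overline\nabla\varphi|\bigr).
\]
Apply Gauss--Bonnet to the superlevel sets and integrate with the coarea formula:
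\[
 -\int K\varphi\le C+C\int\bigl(|\overline\nabla{}^2\varphi|+(1+|S|)\,|\overline\nabla\varphi|\bigr).
\]
Since $-K\ge\frac12|S|^2-C$, Young's inequality gives
\begin{equation}\label{eq:GB}
 \int|S|^2\psi^2\le C\varepsilon^{-2}\mathcal A(r+\varepsilon).
\end{equation}

\emph{Step 2: the integral of $\bar\mu$.} By \eqref{eq:main},
$h=\max\{\log\bar\mu,0\}$ satisfies
\[
 \Delta h\ge2H\bar\mu-C(1+|S|^2)
\]
in the viscosity sense; where $\bar\mu\le1$ this holds because $h$ attains its
minimum. The right side is continuous, so the inequality holds for distributions
too. Test it with $\psi^4$, and use $h\le2\sqrt{\bar\mu}$,
$|\Delta\psi^4|\le C\varepsilon^{-2}\psi^2$ and \eqref{eq:GB}. We obtain
\[
 \int_{\Sigma_r}(1+\bar\mu)\le C\varepsilon^{-4}\mathcal A(r+\varepsilon).
\]

\emph{Step 3: the integral of $1/(1+\bar\mu)$.} For $|X|\le1$,
\[
 \ip s{f(\exp_xX)}\ge\ip XN-C(1+\mu)|X|^2 .
\]
So $\overline\Omega$ contains the geodesic ball of radius $c/(1+\bar\mu(x))$ tangent
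to $\Sigma$ at $x$. The open inner normal segments of this length are therefore
disjoint. As $|S|\le C(1+\bar\mu)$, the normal exponential map has Jacobian at least
$\frac12$ along them if $c$ is small. Comparing with the volume of an ambient ball,
\[
 \int_{\Sigma_1}\frac1{1+\bar\mu}\le C .
\]

\emph{Step 4: iteration.} By the Cauchy--Schwarz inequality,
$\mathcal A(r)^2\le C\varepsilon^{-4}\mathcal A(r+\varepsilon)$. For $r_j=1-2^{-j}$
this reads $\log\mathcal A(r_j)\le Cj+\frac12\log\mathcal A(r_{j+1})$. Since
$\mathcal A(1)$ is finite, it follows that $\mathcal A(\frac12)\le C$. A covering
argument and \eqref{eq:GB} finish the proof.
\end{proof}

\begin{lemma}\label{lem:curv}
The second fundamental form of $\Sigma$ is bounded.
\end{lemma}

\begin{proof}
Suppose not. The usual choice of points gives a divergent sequence $x_j$, with
$\varepsilon_j=|S(x_j)|^{-1}\to0$, such that the pointed immersions rescaled by
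$1/\varepsilon_j$ converge to a complete nonflat minimal immersion $M\to\R^3$. The
surface $M$ has finite total curvature by Lemma~\ref{lem:area}, and genus zero
because the ends of $\Sigma$ are annuli. It has no transverse self-intersection, so
it is a finite covering of an embedded minimal surface, again of genus zero and
finite total curvature. By the theorem of L\'opez and Ros \cite{LR}, the latter is a
catenoid. The neck yields simple closed curves $\Gamma_j$ near $x_j$, of length
$O(\varepsilon_j)$. The integral of their unit conormal $\eta$ is
$\varepsilon_j(\mathbf F+o(1))$, with $\mathbf F\ne0$.

For a Killing field $Y$ consider the flux
\[
 \mathcal F_j(Y)=\int_{\Gamma_j}\ip Y\eta-2H\int_{D_j}\ip Y{N_{D_j}},
\]
where $D_j$ is a suitably oriented singular disc of area $O(\varepsilon_j^2)$
spanning $\Gamma_j$. The flux depends only on the class of $\Gamma_j$ in
$H_1(\Sigma)$, except that for $\kappa=1$ this class determines $\mathcal F_j(\xi)$
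only modulo $8\pi H$. Let $Y_1,Y_2$ be orthonormal infinitesimal translations of
$M^2(\kappa)$ at a point, and let $Y_0$ be the infinitesimal rotation about it. The
number
\[
 \mathcal I_j=\mathcal F_j(\xi)^2+\mathcal F_j(Y_1)^2+\mathcal F_j(Y_2)^2+\kappa\,\mathcal F_j(Y_0)^2
\]
is independent of the point, by invariance of the Killing form. Simple closed curves
in the ends represent finitely many homology classes, so the numbers $\mathcal I_j$
lie in a closed discrete subset of $\R$. But at the projection of $x_j$ we compute
$\mathcal I_j=\varepsilon_j^2(|\mathbf F|^2+o(1))$, which is positive and tends to
zero. This is a contradiction.
\end{proof}

By Lemma~\ref{lem:curv} and elliptic regularity, $\Sigma$ has bounded geometry.

\subsection{Short loops in the ends}
Let $d_\Omega$ be the length metric of $\overline\Omega$. Put $\kappa_-=1$ if
$\kappa=-1$ and $\kappa_-=0$ if $\kappa=1$, so that $2H>\kappa_-$.

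\begin{lemma}\label{lem:chord}
Every point of $\Omega$ is within distance $C$ of $\Sigma$, and
$d_\Sigma(x,y)\le C(1+d_\Omega(x,y))$ for all $x,y\in\Sigma$.
\end{lemma}

\begin{proof}
Along a geodesic of $\MR$ there are parallel orthonormal normal fields $E_1,E_2$
that span, with the tangent vector, planes of curvature $0$ and at least
$-\kappa_-$, respectively. Suppose that a geodesic of length $l$ realizes the
distance from a point of $\Omega$ to $\Sigma$. Second variation gives
$2H\le2/l+\kappa_-$, which proves the first claim.

Let $\eta$ be a smooth, compactly supported function on $\Sigma$ with
$|\nabla\eta|\le1$ and $|\nabla^2\eta|\le1$. By bounded geometry, for given $x,y$ it
can be chosen with $\eta(y)-\eta(x)\ge c\,d_\Sigma(x,y)-1$. So it suffices to bound
\[
 \Lambda=\sup_{x\ne y}\frac{\eta(y)-\eta(x)}{d_\Omega(x,y)}
\]
independently of $\eta$. Assume $\Lambda>2$.

As $\Sigma$ is properly embedded and $\eta$ has compact support, $d_\Omega(x,y)$
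lies between two positive constants whenever the quotient exceeds $2$. Hence
$\Lambda$ is attained by a path in $\overline\Omega$. Each subpath with ends on
$\Sigma$ also attains it, so the path meets $\Sigma$ finitely many times. Passing to
a subpath, we get a geodesic $\Gamma$ from $x$ to $y$, of length $l$, whose interior
lies in $\Omega$.

This geodesic is transverse to $\Sigma$. Indeed, if it were tangent at an end, we
could slide that end along $\Sigma$ by $\varepsilon$ and shorten the path by
$\varepsilon+O(\varepsilon^2)$. This changes $\eta$ by at most $\varepsilon$, and
would increase the quotient. So all nearby curves with ends on $\Sigma$ lie in
$\overline\Omega$, and among them $\Gamma$ minimizes
$\Lambda\cdot\text{length}-\eta(y)+\eta(x)$. By first variation, the tangential part
of $\Gamma'$ has length at most $1/\Lambda$ at both ends.

Now take the fields $E_1$ and $\phi E_2$, where $\phi''=\kappa_-\phi$ and $\phi=1$
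at both ends. Their index forms add up to at most $2\kappa_-$. Add multiples of
$\Gamma'$, of size $O(1/\Lambda)$, to make them tangent to $\Sigma$ at the ends; this
does not affect the index forms. The sum of the two second variations gives
\[
 0\le\Lambda\,(2\kappa_--4H+C/\Lambda)+C .
\]
Since $2H>\kappa_-$, this bounds $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:loops}
Each end of $\Sigma$ contains a divergent sequence of loops of bounded length that
are not null-homologous in that end.
\end{lemma}

\begin{proof}
Let $\rho\ge0$ be a smooth proper function on $\MR$, and let $r$ be a large regular
value of $\rho$ and of $\rho|_\Sigma$. Then $D=\overline\Omega\cap\{\rho=r\}$ is a
compact oriented surface. The part of $\partial D$ in an annular end generates the
first homology of that end.

Triangulate $D$ with edges of length at most $1$. To each vertex assign a nearest
point of $\Sigma$. To each edge assign a path in $\Sigma$ joining the points assigned
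to its vertices, taking the edge itself if it lies in $\partial D$. By
Lemma~\ref{lem:chord}, these paths can be chosen of length at most $C$. Each triangle
thus gives a loop of length at most $3C$ within bounded distance of $D$. For large
$r$, each loop lies in a single end. The sum of all the loops is the cycle
$\partial D$. So in each end at least one of them is not null-homologous.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Part (a) is Lemma~\ref{lem:curv}. Fix an end, and let $\Gamma_j$ be the loops of
Lemma~\ref{lem:loops}. We may assume that their unit neighborhoods are disjoint.
These neighborhoods have bounded area, and every path running out the end has length
at least $1$ in each of them. So the end has infinite modulus. It is conformally a
half-cylinder $\{\operatorname{Re}\zeta\ge0\}/2\pi i\mathbb Z$, on which
$\Q=Q(\zeta)\,d\zeta^2$, and $b$ is a constant multiple of $|Q|\,|\nabla\zeta|^2$.

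By bounded geometry, each point of $\Sigma$ is the center of a conformal chart on the
unit disc with conformal factor between $c$ and $C$. Far out in the end, $\zeta$ lifts
to a univalent function in these charts. Its image contains no disc of radius greater
than $\pi$, so $|\nabla\zeta|\le C$ by Koebe's theorem. By Koebe's distortion theorem,
$|\nabla\zeta|$ varies by a bounded factor along $\Gamma_j$. Since
$\int_{\Gamma_j}|d\zeta|\ge2\pi$, we get $|\nabla\zeta|\ge c$ on $\Gamma_j$. Hence
$|Q|\le C$ on all the loops, and by the maximum principle $Q$ is bounded. So $Q$ has
a limit at infinity.

If this limit were zero, then $b\to0$ in the end. A pointed limit of $\Sigma$ along
the end would be complete with $\Q\equiv0$, hence a sphere, and $\Sigma$ would be
compact. So the limit is nonzero, and $\Q$ has a double pole in the coordinate
$e^{-\zeta}$. This proves (b).

It follows that $g_0$ is complete on each end and has no singularities far out. By
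Lemma~\ref{lem:KO}, $\bar\mu/b\to1$ at infinity. Let $\Sigma_\infty$ be a pointed
limit as in (c), which exists by (a). It is complete and is not a sphere. So its
Abresch--Rosenberg differential is not identically zero, and by Hurwitz's theorem it
has no zeros. The balls $\cK(x,b(x))$, $x\in\Sigma_\infty$, are limits of inscribed
balls, so $\Sigma_\infty$ does not meet their interiors. Now
Proposition~\ref{prop:rigid} gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:annuli}]
By Theorem~\ref{thm:finite}(b), $\Q$ extends to a meromorphic quadratic differential
on the sphere with two double poles. Its divisor has degree $-4$, so it has no zeros,
and $g_0$ is a complete flat metric. Lemma~\ref{lem:KO} gives $\bar\mu=b$, and
Proposition~\ref{prop:rigid} shows that $\Sigma$ is an unduloid.

In $\HH^2\times\R$ all unduloids are properly embedded, by
Proposition~\ref{prop:embedded}. The ball $\cK(t)$ is inscribed and touches the
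unduloid along a curve, so it is the largest inscribed ball at the points of that
curve. Hence the surface determines the family $\cK(t)$, and with it $a$ and $\alpha$.
\end{proof}

\appendix
\section{Auxiliary computations}

We keep the notation of the proof of Proposition~\ref{prop:main}, and put
$n=\ip\bn F/\delta$ and $B_T=B(T,T)$. From $\ip sF=0$ we have
$\ip{\bn+Pf}F=\lambda\delta$. Together with \eqref{eq:Pf}, this gives
\begin{equation}\label{eq:n}
 n=\lambda+2H+k\theta=\mu+H-\tfrac12kR^2+k\theta .
\end{equation}

\begin{fact}\label{fact:identity}
Identity \eqref{eq:identity} holds.
\end{fact}

\begin{proof}
By \eqref{eq:codazzi}, $\dv A=\nabla\mu$. Take the divergence of \eqref{eq:ds}.
Modulo $s$ and the image of $ds$, which are orthogonal to $F$, we find
\[
 \Delta s\equiv\ip A{\nabla^2f}+df(\nabla\mu+\iota)+(\dv\iota)f .
\]
Since $\ip BS=2b^2+kB_T$, equation \eqref{eq:hess} gives
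\[
 \ip A{\nabla^2f}=(2\mu H-2b^2-kB_T)\,\bn+k(\mu R^2-B_T)\,Pf-2\mu\kappa p .
\]
Subtracting $2\mu$ times \eqref{eq:Ps}, we obtain
\[
 \ip A{\nabla^2f}-2\mu Ps=2(\mu^2-b^2)\,\bn+C_0(\bn+Pf)-2\mu\,df(\beta),
\]
where $C_0=-kB_T-2\mu(\mu+H+ku^2)$. Condition \eqref{eq:first} is equivalent to
$\nabla\mu=2\mu\beta-Aw$. As $\ip{df(X)}F=-\delta\ip vX$, the left side of
\eqref{eq:identity} equals
\begin{equation}\label{eq:mid}
 2(\mu^2-b^2)n+C_0\lambda+A(v,v+w)-\dv\iota .
\end{equation}
By \eqref{eq:structure} and $B^2=b^2I$,
\begin{align*}
 \dv\iota&=\Delta\mu-\ip{\nabla\mu}\beta-\ip{\mu I+B}{\nabla\beta},\\
 \ip{\nabla\mu}\beta&=2\mu|\beta|^2-A(w,\beta),\\
 \ip{\mu I+B}{\nabla\beta}&=B(\beta,\beta)+2ku^2(\mu H+b^2)-k(b^2+\mu E)R^2-k(\mu+E)B_T,\\
 A(v,v+w)&=2A(w,w)-3A(w,\beta)+\mu|\beta|^2-B(\beta,\beta).
\end{align*}
Since $A^2=2\mu A-(\mu^2-b^2)I$, we also have
\[
 \frac{|\nabla\mu|^2}\mu=2A(w,w)-\frac{\mu^2-b^2}\mu\,|w|^2-4A(w,\beta)+4\mu|\beta|^2 .
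\]
Finally, the Gauss equation reads
\[
 K=E\bigl(H-\tfrac12kR^2\bigr)+2Hku^2-b^2-kB_T .
\]
Substitute all this in \eqref{eq:mid}. The terms in $A(w,\beta)$, $B(\beta,\beta)$
and $B_T$ drop out, and we are left with
\[
 -\mu(\Delta\log\mu-2K)+(\mu^2-b^2)\Bigl(2n+\frac{|w|^2}\mu\Bigr)+\Pi,
\]
where
\begin{align*}
 \Pi={}&-2\mu(\mu-E)(\mu+H+ku^2)-\mu k^2u^2R^2+2ku^2(\mu H+b^2)\\
 &-k(b^2+\mu E)R^2-2\mu\bigl[E(H-\tfrac12kR^2)+2Hku^2-b^2\bigr].
\end{align*}
The coefficient of the monomial $\mu$ in $\Pi$ is $ku^2(2E-2H-kR^2)=0$. The other
terms give
\[
 \Pi=-(\mu^2-b^2)(2\mu+2ku^2-kR^2).
\]
By \eqref{eq:n}, $2n-2\mu-2ku^2+kR^2=2H+2k(\theta-u^2)$, and \eqref{eq:identity}
follows.
\end{proof}

\begin{fact}\label{fact:sign}
The number $\Upsilon$ defined in \eqref{eq:Ups} is nonnegative.
\end{fact}

\begin{proof}
For an ambient vector $X$ at $x_0$, let $X_v=\ip X\xi$ and let $X_h$ be its
horizontal part. Consider the bilinear form
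\[
 \mathfrak q(X,Y)=(1-\theta)X_vY_v-\theta\ip{X_h}{Y_h}.
\]
The ambient gradient of $\log\delta$ is $G=v-nN$. By \eqref{eq:eikonal},
\[
 G_v^2=\frac{2\theta}\delta+\kappa\chi\theta^2,\qquad
 |G_h|^2=\frac{2(1-\theta)}\delta-\kappa(1-\theta)^2 .
\]
Put $X=u\xi-(1-\theta)N$, so that $X_v=\theta u$ and $X_h=-(1-\theta)N_h$. Using
$\kappa=2Hk$ and $\kappa\chi=2Hk+k^2$, we find
\begin{gather*}
 \mathfrak q(G,G)=k\theta(1-\theta)(2H+k\theta),\qquad \mathfrak q(G,X)=-\theta(1-\theta)n,\\
 \mathfrak q(X,X)=\theta(1-\theta)(\theta-R^2).
\end{gather*}
Let $\nu=\mu+E$ and $W=w-\nu N$. By \eqref{eq:n}, $W=G+kX$, and hence
\[
 \mathfrak q(W,W)=-2k\mu\,\theta(1-\theta).
\]
Since $|W|^2=|w|^2+\nu^2$, this means that
\[
 W_v^2=\theta(\Upsilon+a_v),\qquad |W_h|^2=(1-\theta)(\Upsilon+a_h),
\]
where $a_v=\nu^2-2k\mu R^2$ and $a_h=\nu^2+2k\mu u^2$. From $\nu^2\ge4\mu E$ we get
$a_v\ge4\mu H>0$ and $a_h\ge4\mu H\chi>0$. Also $u^2a_v+R^2a_h=\nu^2$. The
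Cauchy--Schwarz inequality now gives
\[
 \nu^2=\ip WN^2\le\nu^2\Bigl(\frac{W_v^2}{a_v}+\frac{|W_h|^2}{a_h}\Bigr)
 =\nu^2+\nu^2\,\Upsilon\Bigl(\frac\theta{a_v}+\frac{1-\theta}{a_h}\Bigr).
\]
Therefore $\Upsilon\ge0$.
\end{proof}

\end{document}
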